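\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage,amsmath,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\G{\mathbb G}
\def\K{\mathbb K}
\def\C{\mathcal C}
\def\E{\mathcal E}
\def\eps{\varepsilon}
\def\Om{\Omega}
\def\bOm{\overline\Omega}
\DeclareMathOperator*{\osc}{osc}

\title[Maximal regularity for subelliptic Neumann problems]{Maximal regularity for subelliptic Neumann problems with characteristic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Neumann problem for the equation $\lambda u-Lu=f$ in $\Om$, where $L=\sum_jX_j^2$ is the sub-Laplacian of a Carnot group. We ask whether the second derivatives $X_iX_ju$ of the weak solution are as integrable as $f$ up to the boundary, characteristic points included. We prove that they are, in $L^p$ for $1<p\le 2$, whenever the group has step two and $\Om$ is a bounded $C^2$ open set. No assumption is made on the characteristic set. The restrictions on the exponent and on the step are both necessary: for every $p>2$ the estimate fails in a smooth domain of the first Heisenberg group, and for $p=2$ it fails in a smooth domain of the Engel group.
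\end{abstract}

\maketitle

\section{Introduction}

In the interior of a domain, the sub-Laplacian $L=\sum_jX_j^2$ of a Carnot group behaves much like the Laplacian: if $Lu\in L^p$, $1<p<\infty$, then $X_iX_ju\in L^p_{loc}$, see \cite{Fo}. The analogy breaks down at the characteristic points of the boundary, where all the fields $X_j$ are tangent to it. Such points are often forced by topology. In the first Heisenberg group $\mathbb H^1$, for instance, they occur on every smooth surface diffeomorphic to a sphere.

The usual boundary techniques degenerate there. No horizontal direction is transversal, the horizontal curvature is in general unbounded, and under the dilations of the group a smooth boundary does not flatten out but converges to a quadric.

Accordingly, most of the regularity theory concerns noncharacteristic points. We mention \cite{KN,J1}, the Schauder estimates of \cite{BCC,BGM} for the Dirichlet problem, and the recent theory of \cite{St1,St2}, which allows general boundary conditions. For the Dirichlet problem there are also results at characteristic points. Jerison \cite{J2} showed that a smooth boundary may act there like a conical one, and second order expansions in a characteristic half-space are proved in \cite{AT}. Garofalo \cite{Ga} obtained global $L^2$ bounds for second derivatives of functions that vanish at the boundary, under a convexity assumption on the function and geometric assumptions on the domain.

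Less is known for the Neumann problem. Layer potentials were used in the Kor\'anyi ball in \cite{DKM} and in flag domains in \cite{OV}. Weak solutions in general domains were constructed in \cite{N1,DGN,N2}, and in \cite{N2} the question of their regularity is left open. We know of no global second order estimate for the Neumann problem in a domain with characteristic points.

In this paper we prove such an estimate for
\begin{equation}\label{problem}
\left\{\begin{array}{ll}
\lambda u-Lu=f&\mbox{in }\Om,\\[1mm]
Xu\cdot Xg=0&\mbox{on }\partial\Om,
\end{array}\right.
\end{equation}
where $\lambda>0$, $Xu=(X_1u,\dots,X_mu)$, and $\Om=\{g>0\}$ is any bounded $C^2$ open set in any Carnot group of step two. A weak solution is a function $u$ in $S^{1,2}(\Om)=\{u\in L^2(\Om):Xu\in L^2(\Om)\}$ such that
\begin{equation}\label{weak}
\E(u,\phi):=\int_\Om(\lambda u\phi+Xu\cdot X\phi)=\int_\Om f\phi,\qquad \phi\in S^{1,2}(\Om).
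\end{equation}
Our main result (Theorem \ref{Th:main} and Corollary \ref{Cor:Lp}) is
\begin{equation}\label{main}
\sum_{i,j=1}^m\|X_iX_ju\|_{L^p(\Om)}\le C\|f\|_{L^p(\Om)},\qquad 1<p\le2 .
\end{equation}
The proof for $p=2$ is organized around the function $\rho=|Xg|+g^{1/2}$, which vanishes exactly at the characteristic points and measures the scale below which the boundary looks noncharacteristic. It has two steps.

\medskip
{\em Step 1.} We bound $\|X_iX_ju\|_{L^2}$ by $\|Lu\|_{L^2}+\|\rho^{-1}Xu\|_{L^2}$.

\medskip
{\em Step 2.} We bound $\|\rho^{-1}Xu\|_{L^2}$ by $\|f\|_{L^2}$.

\medskip
In Step 1 we work at the scale $\rho$ and approximate $L$ by elliptic operators, as in \cite{KN}. For the approximating problems we integrate the square of the Hessian by parts. The boundary condition reduces the boundary integral to a curvature term that contains only first derivatives, and a trace inequality absorbs it, with constants that are uniform in the approximation. This scheme is classical, see \cite[Ch.~3]{Gr}; see also \cite{DPL} for a dimension free version and \cite{Ga} for the Dirichlet identity in Carnot groups. Here the commutators produce a further term, of the same order as the main one. We control it by estimating half a derivative of $Xu$ in the vertical directions.

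Step 2 is a competition between the size of the set where $\rho$ is small and the decay of the oscillation of solutions near it. Let $z_0$ be a characteristic point. The matrix $(X_iX_jg(z_0))$ is never symmetric, so it is not zero. If its rank is at least two, the characteristic set has homogeneous codimension at least four near $z_0$, and any H\"older exponent is enough. If the rank is one, the codimension may be three, and we need a H\"older exponent strictly larger than $1/2$. The general theory does not provide it. We obtain it by a blow-up argument, in the spirit of \cite{Ko,Si}, which leads in every group of step two to the same planar problem: the Neumann problem for the Grushin operator
$$\partial_\ell^2+\ell^2\partial_\tau^2\qquad\mbox{in }\{\tau+c\ell^2>0\}.$$
Its first nonconstant homogeneous solution has a degree $\beta_c$ that is larger than $1/2$ for every $c\in\R$, and tends to $1/2$ as $c\to+\infty$. So the exponent is always large enough for $p=2$, but there is no uniform margin.

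The range $1<p<2$ follows from the case $p=2$ by the obstacle decomposition used for Riesz transforms by Ouyang, Spector and Stockdale \cite{OSS}.

The last section shows that the result is sharp. For each $p>2$ there is a bounded smooth domain in $\mathbb H^1$ where \eqref{main} is false, and in the Engel group, which has step three, it may be false for $p=2$. We do not know whether $C^2$ can be weakened to $C^{1,1}$.

\section{Notation and preliminaries}

\subsection{Groups of step two}
Let $[\cdot,\cdot]:\R^m\times\R^m\to\R^k$ be bilinear and skew-symmetric, with values that span $\R^k$. The group $\G$ is $\R^n=\R^m\times\R^k$ with the product
$$(x,t)(x',t')=(x+x',\,t+t'+\tfrac12[x,x']).$$
Every Carnot group of step two has this form. We use the left invariant fields
$$X_j=\partial_{x_j}+\tfrac12[x,e_j]\cdot T,\qquad T=(T_1,\dots,T_k)=(\partial_{t_1},\dots,\partial_{t_k}),$$
which satisfy $[X_i,X_j]=[e_i,e_j]\cdot T$. We write $X^2u$ for the matrix $(X_iX_ju)$. Lebesgue measure is invariant under left and right translations. The dilations are $\delta_r(x,t)=(rx,r^2t)$, and $Q=m+2k$. We denote by $d$ the Carnot--Carath\'eodory distance and by $B(z,r)$ its open balls. We set $d(z)=d(0,z)$, so that $d(x,t)$ is comparable to $|x|+|t|^{1/2}$.

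Throughout, $\Om=\{g>0\}$ is bounded, $g\in C^2(\G)$, and the Euclidean gradient of $g$ does not vanish on $\{g=0\}$. We set $\Om(z,r)=\Om\cap B(z,r)$ and
$$\rho=|Xg|+g^{1/2}\quad\mbox{in }\bOm,\qquad \Sigma=\{z\in\bOm:\rho(z)=0\}.$$
Thus $\Sigma$ is the characteristic set. Integrating $X^2g$ along a geodesic gives
\begin{equation}\label{slow}
|Xg(z')|+|g(z')|^{1/2}\le C_0\big(\rho(z)+d(z,z')\big)
\end{equation}
for $z\in\bOm$ and $z'$ in a fixed bounded neighborhood of $\bOm$. Exchanging $z$ and $z'$, we see that $\rho$ is comparable to $\rho(z)$ in $\bOm\cap B(z,\rho(z)/2C_0)$. Unless otherwise stated, constants depend only on $\G$, $g$ and $\lambda$.

\subsection{Sobolev spaces}
The derivatives in the definition of $S^{1,2}(\Om)$ are distributional, and $S^{2,2}(\Om)$ consists of the $u\in S^{1,2}(\Om)$ with $X^2u\in L^2(\Om)$. The Euclidean Sobolev spaces are denoted by $H^1$ and $H^2$. The space $C^\infty(\bOm)$ is dense in $S^{1,2}(\Om)$. To see this, localize, push the function across the boundary by a small left translation in a transversal direction, and mollify by left translations; both operations commute with $X$. For $f\in L^2(\Om)$ problem \eqref{weak} has a unique solution $u=Rf$, and $\|u\|_{S^{1,2}}\le C\|f\|_{L^2}$.

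\begin{Definition}
A function $h\in S^{1,2}(\Om(z,r))$ is $N$-harmonic in $\Om(z,r)$ if $\int Xh\cdot X\phi=0$ for every $\phi\in S^{1,2}(\Om)$ that vanishes outside a compact subset of $B(z,r)$.
\end{Definition}

We need the following known facts.

\begin{Proposition}\label{Pr:known}
There are $K\ge2$, $q>2$, $\alpha\in(0,1)$ and $r_0,C>0$ such that, for $z\in\bOm$ and $0<s\le r\le r_0$:
\begin{itemize}
\item[(i)] $|\Om(z,r)|\ge r^Q/C$;
\item[(ii)] if $u\in S^{1,2}(\Om)$ and $\bar u$ is its mean on $\Om(z,r)$, then
$$\|u-\bar u\|_{L^q(\Om(z,r))}\le Cr^{1-Q/2+Q/q}\|Xu\|_{L^2(\Om(z,Kr))};$$
\item[(iii)] if $h$ is $N$-harmonic in $\Om(z,Kr)$, then it is continuous in $\bOm\cap B(z,r)$ and
$$\osc_{\Om(z,s)}h\le C(s/r)^\alpha r^{1-Q/2}\|Xh\|_{L^2(\Om(z,Kr))}.$$
\end{itemize}
\end{Proposition}

Indeed, bounded $C^{1,1}$ domains in groups of step two are uniform domains \cite{MM}, which gives (i). The Poincar\'e inequality of $\G$ \cite{J3} is inherited by uniform domains and their closures \cite{BS}, and it improves to (ii) by \cite[Thm.~5.1]{HK}. Statement (iii) is the De Giorgi theorem \cite{KS} in the metric measure space $\bOm$. If $\Om$ is not connected, one applies these results to its finitely many components, whose closures are disjoint.

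The Caccioppoli inequality and (iii) give, for $h$ that is $N$-harmonic in $\Om(z,2r)$ and for $s\le r\le r_0$,
\begin{equation}\label{osc}
\|Xh\|_{L^2(\Om(z,r))}\le Cr^{Q/2-1}\osc_{\Om(z,2r)}h,\qquad
\osc_{\Om(z,2s)}h\le C(s/r)^\alpha\osc_{\Om(z,2r)}h .
\end{equation}
Suppose next that $v\in S^{1,2}(\Om)$ vanishes outside $B(z,r)$. By (i), it vanishes on half of $\Om(z,Mr)$ for a fixed large $M$. Hence (ii) gives, after decreasing $r_0$,
\begin{equation}\label{sob}
\|v\|_{L^q(\Om)}\le Cr^{1-Q/2+Q/q}\|Xv\|_{L^2(\Om)} .
\end{equation}

\section{Estimates at noncharacteristic points}

Fix $z_0\in\partial\Om\setminus\Sigma$ and let $r=\eps_0\rho(z_0)$, where $\eps_0$ is a small constant. No constant in this section depends on $z_0$. After a rotation of $\R^m$, which changes neither $L$ nor $d$, we may assume that $Xg(z_0)=\rho(z_0)e_1$. The rescaled domain is defined by the function
$$\widetilde g(z)=\frac{g(z_0\,\delta_rz)}{r\rho(z_0)} .$$
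By Taylor's formula, $\widetilde g-x_1$ is $O(\eps_0)$ in the Euclidean $C^2$ norm on any fixed bounded set.

We write the points of $\G$ as $((0,x'),t)\,(x_1e_1,0)$, with $x'\in\R^{m-1}$. In the coordinates $(x_1,x',t)$ we have $X_1=\partial_{x_1}$ and $T_l=\partial_{t_l}$. For $j\ge2$, $X_j-\partial_{x_j}$ is a combination of the $T_l$ with affine coefficients. If $\eps_0$ is small, the rescaled domain is given in a large box by $x_1>\varphi(x',t)$, with $\varphi(0)=0$ and $\|\varphi\|_{C^2}\le1$. We replace $x_1$ by $\sigma=x_1-\varphi(x',t)$ and set
$$D_s=\{0<\sigma<s,\ |x'|<s,\ |t|<s\},\qquad s\le4 .$$
Both changes of variables have Jacobian $1$. From now on $\partial_{t_l}$ and $\nabla$ refer to the coordinates $(\sigma,x',t)$. In $D_4$ all our vector fields have coefficients bounded in $C^1$, and
\begin{equation}\label{flat}
X_1=\partial_\sigma,\qquad T_l=\partial_{t_l}-(\partial_{t_l}\varphi)X_1,\qquad |\nabla\psi|\le C(|X\psi|+|\nabla_t\psi|).
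\end{equation}
We modify these coefficients outside $D_4$ so that they are bounded and Lipschitz in the half-space $\R^n_+=\{\sigma>0\}$. In the next two statements $\|\cdot\|$ is the norm of $L^2(\R^n_+)$. For $\xi\in\R^k$ we set $\triangle_\xi\psi(\sigma,x',t)=\psi(\sigma,x',t+\xi)-\psi(\sigma,x',t)$.

\begin{Lemma}\label{Le:diff}
If $\psi\in H^1(\R^n_+)$ vanishes outside $D_{7/2}$ and $|\xi|$ is small enough, then
$$\|\triangle_\xi\psi\|\le C|\xi|^{1/2}\|X\psi\|.$$
\end{Lemma}

\begin{proof}
Let $s=|\xi|^{1/2}$. Since $\xi$ is a combination of the vectors $[e_i,e_j]$, the element $(0,\xi)$ is the product of a bounded number of horizontal elements of length at most $Cs$. We join $(\sigma,x',t)$ to $(\sigma,x',t+\xi)$ in three stages. First we follow $X_1$ for a time $Ms$. Then we multiply on the right by the above horizontal elements. Finally we go back along $X_1$, for the time $Ms-\varphi(x',t+\xi)+\varphi(x',t)$.

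In the second stage $\sigma$ varies by at most $C's$, with $C'$ independent of $M$. Hence for $M$ large and $\xi$ small the path stays in $D_4$, if it starts near the support of $\psi$. Right translations preserve the measure, so the increment of $\psi$ in the second stage has norm at most $Cs\|X\psi\|$. The increments in the other two stages are bounded by $\int_0^{(M+1)s}|X_1\psi(\sigma+\sigma',\cdot)|\,d\sigma'$, evaluated at one of the two endpoints of the path. Their norms are at most $(M+1)s\|X_1\psi\|$.
\end{proof}

For $0<\eps\le1$ we consider the elliptic system of fields
$$Z=(Z_1,\dots,Z_n)=(X_1,\dots,X_m,\eps T_1,\dots,\eps T_k).$$

\begin{Proposition}\label{Pr:local}
Let $u\in H^2(D_4)$ satisfy $Zu\cdot Z\sigma=0$ on $\{\sigma=0\}$, and let $F=\sum_jZ_j^2u$. Then
$$\|X^2u\|_{L^2(D_1)}\le CA,\qquad A:=\|F\|_{L^2(D_4)}+\|Zu\|_{L^2(D_4)}+\|u\|_{L^2(D_4)},$$
with $C$ independent of $\eps$.
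\end{Proposition}

\begin{proof}
{\em First step: vertical derivatives.} Let $\Lambda=(-\Delta_t)^{1/2}$. By Calder\'on's theorem \cite{Ca}, the commutator $[b,\Lambda]$ with a Lipschitz function $b$ is bounded in $L^2(\R^k)$, with norm at most $C\|\nabla_tb\|_\infty$. Therefore $\|[Z_j,\Lambda]v\|\le C\|\nabla v\|$ for $v\in H^2(\R^n_+)$.

Let $\eta$ be smooth, equal to $1$ in $D_2$ and to $0$ in $\R^n_+\setminus D_3$, and set $v=\eta^2u$. Then $Zv=\eta V$, where $V=\eta Zu+2uZ\eta$. By the boundary condition,
$$\int Zv\cdot Z\phi=\int F_1\phi+\int G\cdot Z\phi,\qquad\phi\in H^1(\R^n_+),$$
where $F_1=-\eta^2F-2\eta Z\eta\cdot Zu$ and $G=2\eta uZ\eta$. The norms of $V$, $F_1$ and $G$ are at most $CA$. Choosing $\phi=\Lambda v$ we find
$$\|\Lambda^{1/2}Zv\|^2=\int F_1\Lambda v+\int(G-Zv)\cdot[Z,\Lambda]v+\int V\cdot\big(\Lambda(\eta G)+[\eta,\Lambda]G\big).$$
Since $\eta G=2vZ\eta$, this gives
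\begin{equation}\label{half}
\|\Lambda^{1/2}Zv\|^2\le CA(\|\nabla v\|+A).
\end{equation}

By Plancherel's theorem,
$$\|\Lambda v\|^2=c_k\int_{\R^k}\frac{\|\triangle_\xi^2v\|^2}{|\xi|^{k+2}}\,d\xi,\qquad
\|\Lambda^{1/2}Xv\|^2=c_k'\int_{\R^k}\frac{\|\triangle_\xi Xv\|^2}{|\xi|^{k+1}}\,d\xi .$$
Lemma \ref{Le:diff}, applied to $\psi=\triangle_\xi v$, yields
$$\|\triangle_\xi^2v\|^2\le C|\xi|\big(\|\triangle_\xi Xv\|^2+|\xi|^2\|\nabla v\|^2\big).$$
We use this for $|\xi|\le s_0$, and the bound $\|\triangle^2_\xi v\|\le4\|v\|$ for $|\xi|>s_0$. Together with \eqref{flat} we obtain
$$\|\nabla v\|^2\le C\|\Lambda^{1/2}Zv\|^2+Cs_0\|\nabla v\|^2+Cs_0^{-2}A^2 .$$
Fixing $s_0$ small and using \eqref{half}, we conclude that
\begin{equation}\label{first}
\|\nabla v\|+\|\Lambda^{1/2}Zv\|\le CA .
\end{equation}

{\em Second step: horizontal derivatives.} Let $\zeta$ be smooth, equal to $1$ in $D_1$ and to $0$ in $\R^n_+\setminus D_2$. Set $w_j=\zeta Z_ju=\zeta Z_jv$. By \eqref{first},
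\begin{equation}\label{w}
\|w\|+\|\Lambda^{1/2}w\|+\Big\|\sum_jZ_jw_j\Big\|+\sum_{i,j}\|Z_iw_j-Z_jw_i\|\le CA .
\end{equation}
We regard $W=\sum_jw_jZ_j$ as a Euclidean vector field, in the original coordinates of $\G$. It belongs to $H^1$ and is tangent to the boundary of the rescaled domain. For such fields, \cite[Thm.~3.1.1.1]{Gr} states that
$$\int\big((\mathop{\rm div}W)^2-\mathop{\rm tr}(DW)^2\big)$$
equals, up to the sign, the boundary integral of the second fundamental form evaluated at $(W,W)$. The curvature is uniformly bounded on the support of $W$. So this integral is bounded in modulus by
$$C\int_{\{\sigma=0\}}|w|^2\le 2C\|w\|\,\|X_1w\| .$$
The explicit form of the fields gives $\mathop{\rm div}W=\sum_jZ_jw_j$ and
$$\mathop{\rm tr}(DW)^2=\sum_{i,j}Z_iw_j\,Z_jw_i+\sum_{i,j}w_j[Z_i,Z_j]w_i .$$
Each $[Z_i,Z_j]$ is a combination of the $T_l$ with bounded constant coefficients, and by \eqref{flat}
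$$\Big|\int w_jT_lw_i\Big|\le\|\Lambda^{1/2}w\|^2+C\|w\|\,\|X_1w\| .$$
Finally,
$$\sum_{i,j}(Z_iw_j)^2=\sum_{i,j}Z_iw_j\,Z_jw_i+\frac12\sum_{i,j}(Z_iw_j-Z_jw_i)^2 .$$
In view of \eqref{w}, these formulas give $\|Zw\|^2\le CA^2+CA\|Zw\|$. Hence $\|Zw\|\le CA$.
\end{proof}

We now remove the regularization and add up the local estimates.

\begin{Corollary}\label{Cor:step1}
Let $f\in L^2(\Om)$, $u=Rf$ and $F=f-\lambda u$. Then
\begin{equation}\label{step1}
\int_\Om|X^2u|^2\le C\int_\Om\big(F^2+\rho^{-2}|Xu|^2\big).
\end{equation}
\end{Corollary}

\begin{proof}
Let $u_\eps$ minimize
$$\tfrac12\E(\phi,\phi)+\tfrac{\eps^2}2\int_\Om|T\phi|^2-\int_\Om f\phi$$
in $H^1(\Om)$. It solves a uniformly elliptic conormal problem in a $C^2$ domain, so $u_\eps\in H^2(\Om)$ by \cite[\S2.2.2]{Gr}. Since $H^1(\Om)$ is dense in $S^{1,2}(\Om)$, the minimum values converge as $\eps\to0$ to that of the functional with $\eps=0$. It follows that $u_\eps\to u$ in $S^{1,2}(\Om)$ and $\eps Tu_\eps\to0$ in $L^2(\Om)$.

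Let $z_0$ and $r=\eps_0\rho(z_0)$ be as above. For $\eps\le r$ we apply Proposition \ref{Pr:local}, with parameter $\eps/r$, to $u_\eps(z_0\,\delta_r\cdot)$ minus a constant. We let $\eps\to0$ and estimate the term of order zero by Proposition \ref{Pr:known}(ii). This gives
\begin{equation}\label{ball}
\int_{\Om(z_0,c_1r)}|X^2u|^2\le C\int_{\Om(z_0,C_1r)}\big(F^2+r^{-2}|Xu|^2\big),
\end{equation}
where $c_1$ and $C_1$ do not depend on $\eps_0$. The same inequality holds for concentric balls contained in $\Om$. This follows from the estimate $\|X^2v\|_{L^2}\le C\|Lv\|_{L^2}$ for compactly supported $v$ \cite{Fo}, applied to a cutoff function times $u-\bar u$.

Fix $\eps_0$ small, and then a much smaller constant $c$. For $z\in\Om$, the ball $B(z,c\rho(z))$ is either contained in $\Om$ or contains a boundary point $z_0$. In the latter case $\rho(z_0)$ is comparable to $\rho(z)$. In both cases we get, for some $c_2>0$,
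$$\int_{\Om(z,c_2\rho(z))}|X^2u|^2\le C\int_{\Om(z,\rho(z)/2C_0)}\big(F^2+\rho^{-2}|Xu|^2\big).$$
We multiply by $\rho(z)^{-Q}$ and integrate over $z\in\Om$. Fubini's theorem, \eqref{slow} and Proposition \ref{Pr:known}(i) give \eqref{step1}.
\end{proof}

\section{Approximation by quadric cones}

It remains to estimate $\int\rho^{-2}|Xu|^2$. Fix $z_0\in\Sigma$ and set
$$a=Tg(z_0),\qquad M_{ij}=X_iX_jg(z_0).$$
Since $Xg(z_0)=0$, we have $a\ne0$. Moreover $M_{ij}-M_{ji}=[e_i,e_j]\cdot a$, so $M$ is not symmetric, and its rank is at least one. Let
$$P(x,t)=a\cdot t+\frac12\sum_{i,j}M_{ij}x_ix_j,\qquad\C=\{P>0\}.$$
A computation gives $X_jP=\sum_ix_iM_{ij}$. By Taylor's formula, if $z_j\to z_0$ in $\bOm$, $r_j\to0$ and $\rho(z_j)/r_j\to0$, then
\begin{equation}\label{blow}
r_j^{-2}g(z_j\,\delta_{r_j}z)\to P(z)\qquad\mbox{locally uniformly.}
\end{equation}

The cone $\C$ is invariant under dilations, and near the origin it coincides with a bounded smooth open set. Hence \eqref{osc} holds in $\C$ for all radii. We say that $h$ is $N$-harmonic in $\C$ if it is so in $\C\cap B(0,r)$ for every $r$. By density, it is enough to check this with test functions in $C_c^\infty(\G)$.

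\begin{Proposition}\label{Pr:liouville}
Assume that $M$ has rank one. There is $\beta\in(1/2,1)$ such that every $N$-harmonic function in $\C$ with $|h(z)|\le C(1+d(z))^\beta$ is constant.
\end{Proposition}

\begin{proof}
{\em First step: a map onto the Grushin plane.} Write $M_{ij}=b_ib_j^*$ with $|b|=1$. As $M$ is not symmetric, $b^*=\kappa_1b+\kappa_2b'$, where $b'$ is a unit vector orthogonal to $b$ and $\kappa_2>0$. Define
$$\ell=b\cdot x,\qquad\tau=(P-\kappa_1\ell^2/2)/\kappa_2,\qquad\pi=(\ell,\tau):\G\to\R^2 .$$
Then
\begin{equation}\label{system}
X\ell=b,\qquad X\tau=\ell\,b',
\end{equation}
and $\C=\pi^{-1}(S_c)$, where $S_c=\{\tau+c\ell^2>0\}$ and $c=\kappa_1/2\kappa_2$. We choose $\beta\in(1/2,1)$ smaller than the number $\beta_c$ of Proposition \ref{App}.

A solution of \eqref{system} is determined by its value at one point, and left translates of solutions are solutions. Let $\K=\pi^{-1}(0)$. It follows that $\pi(z_*z)=\pi(z)$ for all $z_*\in\K$ and $z\in\G$. Conversely, if $\pi(z')=\pi(z)$, then $\pi(z'z^{-1}\cdot)=\pi$, so $z'z^{-1}\in\K$. Thus the fibers of $\pi$ are the orbits of $\K$, and $\K$ preserves $\C$.

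{\em Second step: $h$ is constant on the fibers.} Fix $z_*=(x_*,t_*)\in\K$ and set $\mathcal Dh(z)=h(z_*z)-h(z)$. This function is again $N$-harmonic in $\C$. For $z=(x,t)$ we have $z^{-1}z_*z=(x_*,t_*+[x_*,x])$, hence
$$d(z,z_*z)\le C(1+d(z))^{1/2}.$$
Suppose that $|h|\le C(1+d)^s$ with $s\ge0$. Then \eqref{osc}, on a ball of center $z$ and radius comparable to $1+d(z)$, gives $|\mathcal Dh|\le C(1+d)^{s-\alpha/2}$. By iteration, $\mathcal D^Nh$ is bounded for some $N$. Letting $r\to\infty$ in \eqref{osc}, we see that it is constant, so $\mathcal D^{N+1}h=0$. Therefore $j\mapsto h(z_*^jz)$ is a polynomial. It is $O(j^\beta)$ because $z_*^j=(jx_*,jt_*)$, and so it is constant. This proves that $h=U\circ\pi$ for a function $U$ on $\overline{S_c}$.

{\em Third step: conclusion.} The functions $\ell,\tau$ can be completed to polynomial coordinates on $\G$ with constant Jacobian. For $\phi\in C_c^\infty(\G)$, let $\overline\phi\in C_c^\infty(\R^2)$ be its integral along the fibers. Every element of $C_c^\infty(\R^2)$ arises in this way. By \eqref{system}, $X_j$ projects onto $\overline X_j=b_j\partial_\ell+b_j'\ell\partial_\tau$. Both fields are divergence free, so by duality $\overline{X_j\phi}=\overline X_j\overline\phi$. Consequently
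\begin{equation}\label{fiber}
\int_\C X(U\circ\pi)\cdot X\phi=\int_{S_c}\big(U_\ell\overline\phi_\ell+\ell^2U_\tau\overline\phi_\tau\big)\,d\ell\,d\tau .
\end{equation}
So $U$ is a solution in the sense of the Appendix. By the homogeneity of $\pi$, it satisfies $|U|\le C(1+|\ell|+|\tau|^{1/2})^\beta$. Proposition \ref{App}(i) shows that it is constant.
\end{proof}

The next lemma transfers this information to $\Om$.

\begin{Lemma}\label{Le:decay}
Assume that $M$ has rank one, and let $\beta$ be given by Proposition \ref{Pr:liouville}. There are $r_1,C>0$ with the following property. If $z\in\bOm\cap B(z_0,r_1)$, $\rho(z)\le s\le r\le r_1$, $s>0$, and $h$ is $N$-harmonic in $\Om(z,r)$, then
\begin{equation}\label{decay}
\osc_{\Om(z,s)}h\le C(s/r)^\beta\osc_{\Om(z,r)}h .
\end{equation}
\end{Lemma}

\begin{proof}
Suppose not. Then there are $z_j\to z_0$, radii $\rho(z_j)\le s_j\le R_j\to0$, and $N$-harmonic functions $h_j$ such that the quantity
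$$o_j(r)=r^{-\beta}\osc_{\Om(z_j,r)}h_j$$
satisfies $o_j(s_j)>j^2o_j(R_j)$. Since the oscillation increases with $r$ and $\beta<1$, we have $js_j\le R_j$ and $o_j(js_j)>j\,o_j(R_j)$. Choose $r_j\in[js_j,R_j]$ such that $o_j(r_j)$ is at least half of the supremum of $o_j$ in this interval. Then $\rho(z_j)/r_j\to0$. Moreover $R_j/r_j\to\infty$, because
$$\tfrac j2\,o_j(R_j)<o_j(r_j)\le(R_j/r_j)^\beta o_j(R_j).$$
In $\Om_j=\{z:z_j\,\delta_{r_j}z\in\Om\}$ define
$$\widetilde h_j(z)=\frac{h_j(z_j\,\delta_{r_j}z)-h_j(z_j)}{r_j^\beta o_j(r_j)} .$$
The oscillation of $\widetilde h_j$ in $\Om_j\cap B(0,1)$ is $1$, and $|\widetilde h_j|\le2s^\beta$ in $\Om_j\cap B(0,s)$ for $1\le s\le R_j/r_j$.

By \eqref{osc}, on every bounded set the functions $\widetilde h_j$ are uniformly H\"older continuous and have uniformly bounded energy. We extend them across $\partial\Om_j$ with the same local H\"older bounds. A subsequence then converges locally uniformly to a continuous function $h$. By \eqref{blow}, the indicator functions of $\Om_j$ converge a.e.\ to that of $\C$, and all limits of points of $\Om_j$ belong to $\{P\ge0\}=\overline\C$. Hence $h$ is not constant in $\C$, and $|h|\le2(1+d)^\beta$ there.

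The null extensions of $X\widetilde h_j$ converge weakly in $L^2_{loc}(\G)$ to the null extension of $X(h_{|\C})$. Therefore $\int_\C Xh\cdot X\phi=0$ for all $\phi\in C_c^\infty(\G)$. This contradicts Proposition \ref{Pr:liouville}.
\end{proof}

We now combine the decay of the oscillation with a bound for the size of the set where $\rho$ is small. Set $K_1=3K$.

\begin{Lemma}\label{Le:key}
There are $r_2,\delta,C>0$ such that, for $z\in\bOm$, $\rho(z)\le r\le r_2$ and $0<\theta\le1$,
\begin{equation}\label{measure}
|\Om(z,r)\cap\{\rho\le\theta r\}|\le C\theta^3r^Q ,
\end{equation}
and, if $h$ is $N$-harmonic in $\Om(z,K_1r)$,
\begin{equation}\label{key}
\int_{\Om(z,r)\cap\{\rho\le\theta r\}}|Xh|^2\le C\theta^{2+\delta}\int_{\Om(z,K_1r)}|Xh|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
The set $\Sigma$ is compact, and $z$ is close to it if $r_2$ is small. So it is enough to consider $z$ in a small neighborhood of a fixed $z_0\in\Sigma$. Let $\kappa=\min\{2,\mathop{\rm rank}M\}$ and $s=\theta r$.

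Choose an invertible $\kappa\times\kappa$ submatrix $(M_{ij})_{i\in I,\,j\in J}$ and an index $l$ with $a_l\ne0$. Consider the $C^1$ map
$$(x,t)\mapsto\big((X_jg)_{j\in J},\,g\big)(z\,(x,t)).$$
At $z=z_0$, $(x,t)=0$, its Jacobian matrix with respect to $(x_I,t_l)$ is block triangular and invertible. Hence, for $z$ near $z_0$ and $(x,t)$ small, the map is uniformly bi-Lipschitz in $(x_I,t_l)$ when the other variables are fixed. In $B(0,2r)$ these other variables range over a set of measure at most $Cr^{Q-\kappa-2}$. By Fubini's theorem,
$$\big|B(z,2r)\cap\{|Xg|\le C's,\ |g|\le C's^2\}\big|\le Cs^{\kappa+2}r^{Q-\kappa-2}$$
for any fixed $C'$.

Let $\{z_i\}$ be a maximal $s$-separated subset of $\Om(z,r)\cap\{\rho\le s\}$. The balls $B(z_i,s/2)$ are disjoint, and by \eqref{slow} they are contained in the set just estimated. So there are at most $C\theta^{\kappa+2-Q}$ of them. The balls $B(z_i,s)$ cover $\Om(z,r)\cap\{\rho\le s\}$, and \eqref{measure} follows because $\kappa\ge1$.

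Let $\beta'=\alpha$ if $\kappa=2$, and let $\beta'=\beta$ if $\kappa=1$. In both cases $\kappa+2\beta'>2$. By \eqref{osc}, Lemma \ref{Le:decay} and Proposition \ref{Pr:known}(iii),
$$\int_{\Om(z_i,s)}|Xh|^2\le Cs^{Q-2}\theta^{2\beta'}\Big(\osc_{\Om(z,3r)}h\Big)^2\le C\theta^{Q-2+2\beta'}\int_{\Om(z,K_1r)}|Xh|^2 .$$
Summing over $i$ gives \eqref{key}, with $2+\delta=\kappa+2\beta'$.
\end{proof}

\begin{Proposition}\label{Pr:weight}
Let $f\in L^2(\Om)$, $u=Rf$ and $F=f-\lambda u$. Then
\begin{equation}\label{step2}
\int_\Om\rho^{-2}|Xu|^2\le C\int_\Om\big(F^2+|Xu|^2\big).
\end{equation}
\end{Proposition}

\begin{proof}
Fix a small $r_3$, let $\rho(z)\le r\le r_3$, and set $\Om'=\Om(z,K_1r)$. Let $S_0$ be the closure in $S^{1,2}(\Om)$ of the functions that vanish outside a compact subset of $B(z,K_1r)$. By \eqref{measure}, $\int_{\Om'}\rho^{-1}\le Cr^{Q-1}$. Let $\gamma=1-2/q$. H\"older's inequality and \eqref{sob} give
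$$\int_{\Om'}\rho^{-\gamma}v^2\le Cr^{2-\gamma}\int_{\Om'}|Xv|^2,\qquad v\in S_0 .$$
Hence the function $v\in S_0$ defined by $\int Xv\cdot X\phi=\int F\phi$ for all $\phi\in S_0$ satisfies
$$\int_{\Om'}|Xv|^2\le Cr^{2-\gamma}\int_{\Om'}\rho^\gamma F^2 .$$
The difference $h=u-v$ is $N$-harmonic in $\Om'$. By \eqref{key},
$$\int_{\Om(z,r)\cap\{\rho\le\theta r\}}|Xu|^2\le C\theta^{2+\delta}\int_{\Om'}|Xu|^2+Cr^{2-\gamma}\int_{\Om'}\rho^\gamma F^2 .$$

We sum over the points $z$ of a maximal $r$-separated subset of $\{\rho\le r\}$. The corresponding sets $\Om'$ have bounded overlap, and by \eqref{slow} they are contained in $\{\rho\le K_2r\}$ for a fixed $K_2\ge1$. Setting $E(r)=\int_{\{\rho\le r\}}|Xu|^2$, we obtain
\begin{equation}\label{rec}
E(\theta r)\le C\theta^{2+\delta}E(K_2r)+Cr^{2-\gamma}\int_{\{\rho\le K_2r\}}\rho^\gamma F^2,\qquad0<r\le r_3 .
\end{equation}
For $\eps>0$ the integral $I(\eps)=\int_\eps^\infty E(r)r^{-3}dr$ is finite. We multiply \eqref{rec} by $r^{-3}$ and integrate over $(\eps/\theta,r_3)$, for $\eps<\theta r_3$. Since $\rho^\gamma\int_{\rho/K_2}^\infty r^{-1-\gamma}dr$ is a constant, we get
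$$\theta^2I(\eps)\le C\theta^{2+\delta}I(\eps)+C\int_\Om\big(F^2+|Xu|^2\big),$$
with $C$ independent of $\theta$ and $\eps$. We fix $\theta$ so that $C\theta^\delta\le1/2$, and let $\eps\to0$. As $I(\eps)\to\frac12\int_\Om\rho^{-2}|Xu|^2$, the statement follows.
\end{proof}

We can now prove the main result.

\begin{Theorem}\label{Th:main}
Let $\Om$ be a bounded $C^2$ open set in a Carnot group of step two, and let $\lambda>0$. For every $f\in L^2(\Om)$ the weak solution $u$ of \eqref{problem} belongs to $S^{2,2}(\Om)$, and
$$\|u\|_{H^1(\Om)}+\|\rho^{-1}Xu\|_{L^2(\Om)}+\|X^2u\|_{L^2(\Om)}\le C\|f\|_{L^2(\Om)} .$$
\end{Theorem}

\begin{proof}
Combine \eqref{step1} and \eqref{step2} with the bound $\|u\|_{S^{1,2}}\le C\|f\|_{L^2}$. The $H^1$ estimate follows because each $T_l$ is a combination of the commutators $[X_i,X_j]$.
\end{proof}

For $p<2$ we use the decomposition of \cite{OSS}, which is particularly simple for a local operator.

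\begin{Corollary}\label{Cor:Lp}
Under the same assumptions, the operator $\mathcal Tf=(Rf,XRf,X^2Rf)$ is of weak type $(1,1)$. It extends to a bounded operator in $L^p(\Om)$ for $1<p\le2$. In particular \eqref{main} holds.
\end{Corollary}

\begin{proof}
Let $0\le f\in L^2(\Om)$ and $s>0$. Let $v$ minimize
$$\tfrac12\E(v,v)-\int_\Om fv+s\int_\Om|v|$$
in $S^{1,2}(\Om)$. Comparison with $|v|$ shows that $v\ge0$. The Euler--Lagrange condition reads $v=R(f-f_s)$, where $|f_s|\le s$ and $f_s=s$ on $\{v>0\}$. By Theorem \ref{Th:main}, $v\in S^{2,2}(\Om)$. Hence $Xv$ and $X^2v$ vanish a.e.\ on $\{v=0\}$. On that set we thus have $f_s=f\ge0$ and $\mathcal Tf=\mathcal Tf_s$.

The test function $1$ gives $\int f_s=\int f-\lambda\int v\le\int f$. Therefore
$$|\{|\mathcal Tf|>s\}|\le|\{v>0\}|+\frac C{s^2}\int_\Om f_s^2\le\frac{1+C}s\int_\Om f .$$
A general $f$ is split into its positive and negative parts. The Marcinkiewicz theorem gives the last statement.
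\end{proof}

\section{Examples}

\noindent{\em 1. The exponent $2$ cannot be increased.} In $\mathbb H^1$ we use coordinates $(\ell,y,\tau)$ in which $X_1=\partial_\ell$ and $X_2=\partial_y+\ell\partial_\tau$.

\begin{Proposition}
For every $p>2$ there is a bounded $C^\infty$ domain in $\mathbb H^1$ in which \eqref{main} fails.
\end{Proposition}

\begin{proof}
By interpolation with Theorem \ref{Th:main}, we may assume that $p\le6$. By Proposition \ref{App} there is $c\ge1$ such that $\beta_c<1$ and $(2-\beta_c)p\ge3$. Let $U(\ell,\tau)$ be the homogeneous solution of degree $\beta_c$. By \eqref{fiber} it is $N$-harmonic in $\C=\{P>0\}$, where $P=\tau+c\ell^2$.

We cut $U$ off without disturbing the boundary condition. We have $XP\cdot X=\ell(2cX_1+X_2)$, and the field $2cX_1+X_2$ annihilates $y-\ell/2c$ and $\tau-\ell^2/4c$. Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ in $[-1/2,1/2]$, and set
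$$\zeta=\chi(y-\ell/2c)\,\chi(\tau-\ell^2/4c)\,\chi(\ell/4).$$
On $\partial\C$ we have $|\tau-\ell^2/4c|\ge\ell^2$. So the last factor equals $1$ near $\partial\C\cap\mathop{\rm supp}\zeta$, and $X\zeta\cdot XP=0$ on $\partial\C$.

Let $\Om$ be a bounded smooth domain that coincides with $\C$ in a neighborhood of $\mathop{\rm supp}\zeta$. Then $u=\zeta U$ is the weak solution of \eqref{problem} with
$$f=\lambda u-2X\zeta\cdot XU-UL\zeta .$$
Since $|XU|\le C(|\ell|+|\tau|^{1/2})^{\beta_c-1}$ and $6(1-\beta_c)<3$, we have $f\in L^6(\Om)$.

On the other hand, $X^2U$ is independent of $y$ and homogeneous of degree $\beta_c-2$. It does not vanish identically, for otherwise $XU$ would be constant and of negative degree, hence zero. As $(2-\beta_c)p\ge3$, $X^2u$ is not in $L^p$ near the origin.
\end{proof}

\noindent{\em 2. The step cannot be increased.} The Engel group is $\R^4$ with the fields
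$$X_1=\partial_1,\qquad X_2=\partial_2+x_1\partial_3+\tfrac12x_1^2\partial_4 .$$
They are invariant under translations of $x_2,x_3,x_4$, and homogeneous for the weights $(1,1,2,3)$. Weak solutions are defined by \eqref{weak}, as before. In this group a smooth domain may look like the complement of a slit at small scales.

\begin{Proposition}
Let $\Om$ be a bounded smooth domain in the Engel group that coincides with $\{x_4+x_1^2-x_2x_3>0\}$ near the origin. There is $f\in L^2(\Om)$ such that $X^2Rf\notin L^2(\Om)$.
\end{Proposition}

\begin{proof}
Otherwise, by the closed graph theorem, $\|X^2u\|_{L^2}\le C(\|Lu\|_{L^2}+\|u\|_{L^2})$ for all $u$ in the range of $R$. For small $r>0$, let $\Om_r$ be the set $\Om$ written in the variables $y$ defined by
$$x=(ry_1,\ ry_2+r^{5/4},\ r^2y_3+r^{3/2},\ r^3y_4).$$
By scaling, the same inequality holds in $\Om_r$, with a constant independent of $r$. On a bounded set and for $r$ small, the complement of $\Om_r$ is
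$$y_1^2\le r^{1/2}\big((y_2+r^{1/4})(1+r^{1/2}y_3)-r^{1/2}y_4\big).$$
Let $\Gamma=\{y_1=0,\ y_2\ge0\}$ and $\Om_0=\R^4\setminus\Gamma$. For small $r$, any given compact subset of $\Gamma$ is disjoint from $\Om_r$, and any given compact subset of $\Om_0$ is contained in $\Om_r$.

Write $y_2+iy_1=se^{i\vartheta}$ with $0<\vartheta<2\pi$. Let $v=\zeta s^{1/2}\cos(\vartheta/2)$, where $\zeta\in C_c^\infty(\R^4)$ is even in $y_1$ and equals $1$ near the origin. Then $v\in S^{1,2}(\Om_0)$ and $f:=v-Lv\in L^2(\Om_0)$, but $X_1^2v\notin L^2(\Om_0)$. Moreover,
\begin{equation}\label{slit}
\int_{\Om_0}(v\phi+Xv\cdot X\phi)=\int_{\Om_0}f\phi
\end{equation}
for every $\phi\in S^{1,2}(\Om_0)$ with bounded support. To check this, we may assume by truncation that $\phi$ is bounded. Cutting off the set $\{s<\eps\}$ produces an error $O(\eps^{1/2})$. Away from that set $X_1v=O(|y_1|)$ near $\Gamma$, so we can also cut off a neighborhood of $\Gamma$ and integrate by parts.

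Let $u_r$ be the weak solution of the Neumann problem for $u-Lu=f$ in $\Om_r$. The norms of $u_r$, $Xu_r$ and $X^2u_r$ in $L^2(\Om_r)$ are bounded. Along a sequence $r\to0$, their null extensions converge weakly to $u$, $Xu$ and $X^2u$, for some $u\in S^{2,2}(\Om_0)$. Every test function in \eqref{slit} is admissible in $\Om_r$ for $r$ small, so $u$ satisfies \eqref{slit} as well. Testing the difference of the two equations with $u-v$ times dilated cutoff functions gives $u=v$. This is a contradiction.
\end{proof}

\appendix

\section{A Neumann problem for the Grushin operator}

For $c\in\R$ let $S_c=\{(\ell,\tau)\in\R^2:\tau+c\ell^2>0\}$. By a solution in $S_c$ we mean a continuous function $U$ on $\overline{S_c}$ such that $U_\ell$ and $\ell U_\tau$ are square integrable on bounded subsets of $S_c$, and
\begin{equation}\label{grushin}
\int_{S_c}\big(U_\ell\Phi_\ell+\ell^2U_\tau\Phi_\tau\big)\,d\ell\,d\tau=0,\qquad\Phi\in C_c^\infty(\R^2).
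\end{equation}
By mollification, \eqref{grushin} then holds for all compactly supported Lipschitz functions $\Phi$. Homogeneity refers to the dilations $(s\ell,s^2\tau)$.

\begin{Proposition}\label{App}
There are numbers $\beta_c>1/2$, with $\beta_c\to1/2$ as $c\to+\infty$, such that:
\begin{itemize}
\item[(i)] if $U$ is a solution in $S_c$ and $|U|\le C(1+|\ell|+|\tau|^{1/2})^\beta$ with $\beta<\beta_c$, then $U$ is constant;
\item[(ii)] there is a nonconstant solution in $S_c$, homogeneous of degree $\beta_c$, with
$$|U_\ell|+|\ell U_\tau|\le C(|\ell|+|\tau|^{1/2})^{\beta_c-1}.$$
\end{itemize}
\end{Proposition}

\begin{proof}
We set $\ell|\ell|/2=r\sin\vartheta$ and $\tau=r\cos\vartheta$. Then $S_c$ becomes the sector $|\vartheta|<\vartheta_0$, where $\vartheta_0\in(0,\pi)$ and $\cot\vartheta_0=-2c$. With $\omega(\vartheta)=|\sin\vartheta|^{1/2}$, the integral in \eqref{grushin} equals
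$$\sqrt2\int_0^\infty\!\!\int_{-\vartheta_0}^{\vartheta_0}\big(U_r\Phi_r+r^{-2}U_\vartheta\Phi_\vartheta\big)\,r^{3/2}\omega\,d\vartheta\,dr .$$
Both $\omega$ and $1/\omega$ are integrable. So the problem
$$-(\omega\Theta')'=\mu\,\omega\Theta,\qquad\Theta'(\pm\vartheta_0)=0,$$
has eigenvalues $0=\mu_0<\mu_1\le\mu_2\le\dots$, and its eigenfunctions $\Theta_j$ form an orthonormal basis of $L^2(\omega\,d\vartheta)$. Define $\nu_j\ge0$ by $\nu_j(\nu_j+1/2)=\mu_j$, and let $\beta_c=2\nu_1$.

The function $\omega\Theta_j'$ is bounded. Moreover $|\partial_\ell\vartheta|\le|\ell|/r=(2/r)^{1/2}\omega$ and $|\partial_\tau\vartheta|=\omega^2/r$. Hence, as functions of $(\ell,\tau)$,
\begin{equation}\label{lip}
|\partial_\ell\Theta_j|\le C_jr^{-1/2},\qquad|\partial_\tau\Theta_j|\le C_jr^{-1}.
\end{equation}
In particular $\Phi=\chi(r)\Theta_j(\vartheta)$ is an admissible test function when $\chi\in C_c^\infty(0,\infty)$. It shows that the coefficients $U_j(r)=\int U\Theta_j\,\omega\,d\vartheta$ of a solution satisfy
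$$(r^{3/2}U_j')'=\mu_jr^{-1/2}U_j .$$
They are bounded near $r=0$, so $U_j$ is a multiple of $r^{\nu_j}$. Under the assumption of (i) we have $U_j=O(r^{\beta/2})$ at infinity, so $U_j=0$ for $j\ge1$. This proves (i). The function $r^{\nu_1}\Theta_1(\vartheta)$ satisfies \eqref{grushin} by separation of variables, and (ii) follows from \eqref{lip}.

It remains to show that $\mu_1>3/16$, and that $\mu_1\to3/16$ as $\vartheta_0\to\pi$. The substitution $\psi=\omega\Theta'$, whose inverse is $\Theta=-\psi'/(\mu\omega)$, identifies the nonzero eigenvalues $\mu_j$ with those of
$$-(\psi'/\omega)'=\mu\,\psi/\omega,\qquad\psi(\pm\vartheta_0)=0 .$$
Let $\psi>0$ be the first eigenfunction. The function $\psi_0=\cos^{3/2}(\vartheta/2)$ is positive in $(-\pi,\pi)$, and
$$\frac{\psi_0'}\omega=-\frac3{4\sqrt2}\,\mathop{\rm sgn}(\vartheta)\,|\sin(\vartheta/2)|^{1/2},\qquad-\Big(\frac{\psi_0'}\omega\Big)'=\frac3{16}\,\frac{\psi_0}\omega .$$
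Green's formula gives
$$\Big(\mu_1-\frac3{16}\Big)\int_{-\vartheta_0}^{\vartheta_0}\frac{\psi\psi_0}\omega\,d\vartheta=-\Big[\frac{\psi_0\psi'}\omega\Big]_{-\vartheta_0}^{\vartheta_0}>0 .$$
So $\mu_1>3/16$, that is, $\beta_c>1/2$. Finally, $\mu_1$ does not exceed the Rayleigh quotient of $\psi_0-\psi_0(\vartheta_0)$. As $\vartheta_0\to\pi$, this quotient tends to
$$\int_{-\pi}^\pi\frac{(\psi_0')^2}\omega\,d\vartheta\Big/\int_{-\pi}^\pi\frac{\psi_0^2}\omega\,d\vartheta=\frac3{16}.\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} F. Abedin, G. Tralli, \textit{Boundary regularity for subelliptic equations in the Heisenberg group}, arXiv:2506.05151.

\bibitem{BCC} A. Baldi, G. Citti, G. Cupini, \textit{Schauder estimates at the boundary for sub-laplacians in Carnot groups}, arXiv:1610.03270.

\bibitem{BGM} A. Banerjee, N. Garofalo, I. H. Munive, \textit{Higher order boundary Schauder estimates in Carnot groups}, arXiv:2210.12950.

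\bibitem{BS} J. Bj\"orn, N. Shanmugalingam, \textit{Poincar\'e inequalities, uniform domains and extension properties for Newton--Sobolev functions in metric spaces}, J. Math. Anal. Appl. {\bf 332} (2007), 190--208.

\bibitem{Ca} A. P. Calder\'on, \textit{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. {\bf 53} (1965), 1092--1099.

\bibitem{DGN} D. Danielli, N. Garofalo, D.-M. Nhieu, \textit{Non-doubling Ahlfors measures, perimeter measures, and the characterization of the trace spaces of Sobolev functions in Carnot--Carath\'eodory spaces}, Mem. Amer. Math. Soc. {\bf 182} (2006).

\bibitem{DPL} G. Da Prato, A. Lunardi, \textit{Maximal $L^2$ regularity for Dirichlet problems in Hilbert spaces}, J. Math. Pures Appl. {\bf 99} (2013), 741--765.

\bibitem{DKM} S. Dubey, A. Kumar, M. M. Mishra, \textit{Neumann boundary value problem in domains of the Heisenberg group $\mathbb H_n$}, arXiv:1411.6838.

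\bibitem{Fo} G. B. Folland, \textit{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. {\bf 13} (1975), 161--207.

\bibitem{Ga} N. Garofalo, \textit{Geometric second derivative estimates in Carnot groups and convexity}, Manuscripta Math. {\bf 126} (2008), 353--373.

\bibitem{Gr} P. Grisvard, \textit{Elliptic Problems in Nonsmooth Domains}, Pitman, Boston, 1985.

\bibitem{HK} P. Haj\l asz, P. Koskela, \textit{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. {\bf 145} (2000).

\bibitem{J1} D. Jerison, \textit{The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I}, J. Funct. Anal. {\bf 43} (1981), 97--142.

\bibitem{J2} D. Jerison, \textit{The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, II}, J. Funct. Anal. {\bf 43} (1981), 224--257.

\bibitem{J3} D. Jerison, \textit{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. {\bf 53} (1986), 503--523.

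\bibitem{KS} J. Kinnunen, N. Shanmugalingam, \textit{Regularity of quasi-minimizers on metric spaces}, Manuscripta Math. {\bf 105} (2001), 401--423.

\bibitem{KN} J. J. Kohn, L. Nirenberg, \textit{Non-coercive boundary value problems}, Comm. Pure Appl. Math. {\bf 18} (1965), 443--492.

\bibitem{Ko} V. A. Kondrat'ev, \textit{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. {\bf 16} (1967), 209--292.

\bibitem{MM} R. Monti, D. Morbidelli, \textit{Regular domains in homogeneous groups}, Trans. Amer. Math. Soc. {\bf 357} (2005), 2975--3011.

\bibitem{N1} D.-M. Nhieu, \textit{The Neumann problem for sub-Laplacians on Carnot groups and the extension theorem for Sobolev spaces}, Ann. Mat. Pura Appl. {\bf 180} (2001), 1--25.

\bibitem{N2} D.-M. Nhieu, \textit{Existence and uniqueness of variational solution to the Neumann problem for the $p$th sub-Laplacian associated to a system of H\"ormander vector fields}, arXiv:1808.00849.

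\bibitem{OV} T. Orponen, M. Villa, \textit{Sub-elliptic boundary value problems in flag domains}, arXiv:2006.08293.

\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, \textit{A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$}, arXiv:2608.18068.

\bibitem{Si} L. Simon, \textit{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations {\bf 5} (1997), 391--407.

\bibitem{St1} B. Street, \textit{A priori estimates for maximally subelliptic quadratic forms}, arXiv:2602.02441.

\bibitem{St2} B. Street, \textit{Higher-order Gaussian bounds for maximally subelliptic boundary value problems}, arXiv:2609.00245.

\end{thebibliography}
\end{document}
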